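\documentclass[11pt,letterpaper]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1.1in]{geometry}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{conjecture}[theorem]{Conjecture}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\Z}{\mathbb Z}
\newcommand{\T}{\mathbb T}
\newcommand{\E}{\mathbb E}
\renewcommand{\P}{\mathbb P}
\newcommand{\one}{\mathbf 1}
\DeclareMathOperator{\sgn}{sgn}
\DeclareMathOperator{\supp}{supp}
\DeclareMathOperator{\re}{Re}

\begin{document}

\title{The Sharp Entropic Sum-Product Inequality}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We show that a discrete real random variable $X$ of finite Shannon entropy and an independent copy $X'$ always satisfy
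\[
 \max\{H(X+X'),\,H(XX')\}\ge\frac43H(X)-4\log(H(X)+2)-29.
\]
Both the coefficient $\frac43$ and the logarithmic order of the error are optimal. The previous coefficient was $\frac87$, due to Li. The bound follows from an entropic form of Solymosi's inequality conjectured by Li, which we prove for any two independent variables and over any field of characteristic $0$. The main step replaces the sumsets in Solymosi's inequality by additive energies, using M.~Riesz's theorem on conjugate functions. We also obtain the exponent $\frac43$ in the difference-product problem and the exponent $\frac83$ in the Balog--Wooley decomposition.
\end{abstract}

\maketitle

\section{Introduction}

Erd\H os and Szemer\'edi \cite{ES} discovered that a finite set of numbers must grow polynomially under addition or under multiplication. Over $\R$, the benchmark for this growth is the following inequality of Solymosi. Here and below, logarithms and entropies are taken to base $2$, and $\ln$ is the natural logarithm.

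\begin{theorem}[{\cite[Theorem 2.1]{Sol}}]\label{thm:sol}
Every finite set $A$ of at least two positive reals satisfies
\[
 |A+A|^2\,|AA|\ge\frac{|A|^4}{4\lceil\log|A|\rceil}.
\]
\end{theorem}

Thus $\max\{|A+A|,|AA|\}\ge|A|^{4/3-o(1)}$. Konyagin and Shkredov \cite{KS} raised this exponent slightly, and further refinements include \cite{RS,Cus}. Bloom, Sawin, Schildkraut, and Zhelezov \cite{BSSZ} showed that the true exponent over $\R$ is less than $2$.

Since the work of Ruzsa \cite{Ruz} and Tao \cite{Tao}, many sumset inequalities have acquired counterparts in which sets become independent random variables and log-cardinality becomes Shannon entropy. Goh \cite{Goh} asked for such a counterpart of the sum-product theorem: is there $\delta>0$ such that
\[
 \max\{H(X+X'),H(XX')\}\ge(1+\delta-o(1))H(X)
\]
for i.i.d.\ discrete real $X,X'$, as $H(X)\to\infty$? Li, Gavalakis, and Kontoyiannis \cite[Example 3]{LGK} showed that $\delta\le\frac13$ is necessary, by adding an atom at $0$ to the uniform law on $\{1,\dots,n\}$. Gavalakis, Goh, and Kontoyiannis \cite{GGK} proved lower bounds involving the min-entropy of $X$. Li then answered the question with $\delta=\frac17$, the best earlier value known to us.

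\begin{theorem}[{\cite[Theorem 1.5]{Li}}]\label{thm:li}
If $X,X'$ are i.i.d.\ discrete real random variables and $6\le H(X)<\infty$, then
\[
 \max\{H(X+X'),H(XX')\}\ge\frac87H(X)-18\log H(X)-O(1).
\]
\end{theorem}

Li also obtained $\delta=\frac19$ over arbitrary fields of characteristic $0$, and proposed that Theorem~\ref{thm:sol} should hold for entropy with no loss in the exponents.

\begin{conjecture}[{\cite[Section 1]{Li}}]\label{conj:li}
For i.i.d.\ discrete real $X,X'$ of finite entropy,
\[
 2H(X+X')+H(XX')\ge(4-o(1))H(X)\qquad\text{as }H(X)\to\infty.
\]
\end{conjecture}

Our main theorem shows that the optimal value is $\delta=\frac13$, and it determines the order of the second term.

\begin{theorem}[Sharp entropic sum-product inequality]\label{thm:main}
If $X,X'$ are i.i.d.\ discrete real random variables of finite entropy, then
\begin{equation}\label{eq:main}
 \max\{H(X+X'),H(XX')\}\ge\frac43H(X)-4\log(H(X)+2)-29.
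\end{equation}
Over any field of characteristic $0$, the same holds with an absolute constant in place of the factor $4$ before the logarithm. Conversely, there are an absolute constant $c>0$ and integer-valued $X$ of arbitrarily large finite entropy with
\begin{equation}\label{eq:sharp}
 \max\{H(X+X'),H(XX')\}\le\frac43H(X)-c\log H(X).
\end{equation}
\end{theorem}

We deduce \eqref{eq:main} from the next result. It contains Conjecture~\ref{conj:li}, and it does not require the two variables to have the same law.

\begin{theorem}[Entropic Solymosi inequality]\label{thm:ent}
Let $X,Y$ be independent discrete real random variables with $h=H(X)+H(Y)<\infty$. Then
\begin{equation}\label{eq:ent}
 2H(X+Y)+H(XY)\ge2H(X)+2H(Y)-12\log(h+4)-75.
\end{equation}
Over any field of characteristic $0$, the same holds with an absolute constant in place of $12$.
\end{theorem}

Replacing $Y$ by $-Y$ gives the same bound for $X-Y$. Behind Theorem~\ref{thm:ent} is an inequality between the energies
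\begin{align*}
 E_+(A,B)&=\#\{(a,b,a',b')\in(A\times B)^2:a+b=a'+b'\},\\
 E_\times(A,B)&=\#\{(a,b,a',b')\in(A\times B)^2:ab=a'b'\}.
\end{align*}
We abbreviate $E_+(A)=E_+(A,A)$ and $E_\times(A)=E_\times(A,A)$. The union of an arithmetic and a geometric progression of equal length has both energies of order $|A|^3$, so any such inequality needs a hypothesis. Ours is that every element takes part in its share of additive quadruples.

\begin{definition}\label{def:regular}
For a finite nonempty subset $A$ of an abelian group and $a\in A$, let
\[
 q_A(a)=\#\{(b,c,d)\in A^3:a+b=c+d\}.
\]
We call $A$ \emph{regular} if $q_A(a)\ge E_+(A)/(8|A|)$ for every $a\in A$.
\end{definition}

\begin{theorem}[Energy Solymosi inequality]\label{thm:energy}
Let $A,B\subset\R\setminus\{0\}$ be regular, and let $n=|A||B|$. Then
\[
 E_+(A)\,E_+(B)\,E_\times(A,B)\le2^{61}n^4\log^4(2n).
\]
For regular sets of nonzero elements in any field of characteristic $0$, the left side is at most $n^4(2\log(2n))^{O(1)}$.
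\end{theorem}

Every finite set splits into logarithmically many regular sets (Lemma~\ref{lem:regular}), so regularity costs little. We record two consequences for sets.

\begin{corollary}\label{cor:sets}
Let $A,B$ be finite nonempty subsets of a field of characteristic $0$.
\begin{enumerate}
\item[(a)] For either sign, $|A\pm B|^2\,|AB|\ge(|A||B|)^{2-o(1)}$ as $|A||B|\to\infty$. In particular,
\[
 \max\{|A-A|,|AA|\}\ge|A|^{4/3-o(1)}.
\]
\item[(b)] There is a partition $A=A_1\sqcup A_2$ with $\max\{E_+(A_1),E_\times(A_2)\}\le|A|^{8/3+o(1)}$.
\end{enumerate}
\end{corollary}

Decompositions as in (b) were introduced by Balog and Wooley \cite{BW}. For comparison, over $\R$ Xue \cite{Xue} obtained the exponent $1+\frac{105}{347}$ for the difference-product problem in (a), and the exponent $\frac{30}{11}$ in (b).

\subsection{Proof summary and section overview}
As in Solymosi's proof, the multiplicative energy is governed by a set $P\subseteq A\times B$ lying on $L$ lines through the origin, with about $t$ points on each, and the task is to bound $Lt^2$. Solymosi adds points on neighboring lines and observes that the sums fill disjoint sectors. Two independent samples rarely lie on neighboring lines, so entropy gives no direct control of these sums. Li \cite{Li} controls them through a Ruzsa-type argument, at the price of a factor $3$ in the doubling.

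We use the disjointness of sectors on the Fourier side instead. The exponential sum over $P$ is a sum of $L$ pairwise independent functions, one for each line. We split these functions according to their size and group consecutive lines into blocks. Where only one line of a block contributes, the sum over the block is bounded. Pairwise independence shows that two lines rarely contribute together, so the remainder is small in $L^2$. We then project both parts back onto the sector occupied by the block. By Riesz's theorem the first part stays small in $L^p$, while the remainders of different blocks become orthogonal. This bounds the large values of the exponential sum in $L^4$. Regularity supplies a lower bound for comparison, and Theorem~\ref{thm:energy} follows.

The closest precedent we know for this step is the flat decoupling inequality for disjoint planar cones used by Cushman, Demeter, and Wu \cite{CDW} to study additive energy on convex curves. It too combines orthogonality with the $L^p$ bounds for Riesz projections. An inequality of that type would bound the energy of $P$ by the energies of its collinear pieces, which can be as large as $t^3$. The blocks and the pairwise independence are what let us replace $t^3$ by $t^2$ in the main term.

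Section~\ref{sec:prelim} collects the entropy and Fourier tools and cuts a random variable into nearly uniform regular pieces. Section~\ref{sec:moment} proves the $L^4$ estimate, and Section~\ref{sec:energy} deduces Theorem~\ref{thm:energy}. Section~\ref{sec:main} proves the remaining results, and Section~\ref{sec:open} lists some questions. Subsection~\ref{ss:complex} is needed only for fields other than $\R$. All implied constants are absolute.

\section{Preliminaries}\label{sec:prelim}

\subsection{Entropy}
We need three standard facts about discrete random variables of finite entropy; see \cite{CT}.
\begin{enumerate}
\item[(E1)] $H(W)\ge H(W\mid T)$. If $T$ is a function of $W$, then $H(W)=H(T)+H(W\mid T)$.
\item[(E2)] $-\log\P(W=W')\le H(W)\le\log|\supp W|$, where $W'$ is an independent copy of $W$.
\item[(E3)] If $W$ takes values in $\Z_{\ge0}$, then $H(W)\le\log(1+\E W)+\log e$.
\end{enumerate}

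\subsection{Riesz's multiplier bound}\label{ss:fourier}
Let $F$ be $\R$ or $\C$, and let $\Gamma$ be a finitely generated additive subgroup of $F^2$. Fix an isomorphism $\Gamma\cong\Z^d$. Each $z\in\Gamma$ then gives a character $\chi_z(\xi)=e^{2\pi i z\cdot\xi}$ of $\T^d=(\R/\Z)^d$. Integrals and norms are taken with respect to the Haar probability measure $\mu$ on $\T^d$. For finite $P\subset\Gamma$, put
\[
 f_P=\sum_{z\in P}\chi_z,\qquad\text{so that}\qquad\|f_P\|_2^2=|P|,\qquad\|f_P\|_4^4=E_+(P).
\]
A bounded function $\sigma$ on $\Gamma$ (or on $F^2$) defines an operator $T_\sigma$ on $L^2(\mu)$ by $T_\sigma\chi_z=\sigma(z)\chi_z$. For $2\le p<\infty$, let $\|\sigma\|_{M_p}$ be the norm of $T_\sigma$ on $L^p(\mu)$. This quantity is subadditive and submultiplicative in $\sigma$. We set $\sgn0=0$.

Our analytic input is M.~Riesz's theorem, with the constant found by Pichorides.

\begin{theorem}[\cite{Pic}]\label{thm:riesz}
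For $2\le p<\infty$, the Fourier multiplier $k\mapsto-i\sgn k$ has norm $\cot(\pi/(2p))\le p$ on $L^p(\T)$.
\end{theorem}

The bound is often stated for real functions. It extends to complex $f$ by applying it to $\re(e^{i\theta}f)$ and averaging the $p$th powers over $\theta$. The following transference is classical, and we include its short proof.

\begin{lemma}\label{lem:sign}
If $\phi:F^2\to\R$ is $\R$-linear and $2\le p<\infty$, then $\|\sgn\phi\|_{M_p}\le p$.
\end{lemma}

\begin{proof}
By density it suffices to consider a trigonometric polynomial $f$, with finite frequency set $S\subset\Gamma\cong\Z^d$. On $\Gamma$ we have $\phi(z)=u\cdot z$ for some $u\in\R^d$. The vectors orthogonal to every $z\in S$ with $u\cdot z=0$ form a rational subspace containing $u$. Choose a rational point of this subspace close to $u$ and clear denominators. This gives $v\in\Z^d$ with $\sgn(v\cdot z)=\sgn\phi(z)$ for all $z\in S$.

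For each $\xi$, Theorem~\ref{thm:riesz} applied to $\theta\mapsto f(\xi+\theta v)$ now gives
\[
 \int_0^1|(T_{\sgn\phi}f)(\xi+\theta v)|^p\,d\theta\le p^p\int_0^1|f(\xi+\theta v)|^p\,d\theta.
\]
Integrate over $\xi\in\T^d$.
\end{proof}

From now on, a \emph{line} is a one-dimensional $F$-subspace of $F^2$. We say that $g\in L^2(\mu)$ \emph{lives on} the line $\ell$ if its Fourier coefficients vanish outside $\Gamma\cap\ell$.

\begin{lemma}\label{lem:lines}
\leavevmode
\begin{enumerate}
\item[(a)] If a trigonometric polynomial $g$ lives on $\ell$, then so does $\psi\circ g$ for every bounded Borel function $\psi:\C\to\C$.
\item[(b)] If $g$ and $g'$ live on distinct lines, then $\int gg'=\int g\int g'$.
\end{enumerate}
\end{lemma}

\begin{proof}
(a) Let $N\subseteq\T^d$ be the annihilator of the subgroup $\Gamma\cap\ell$. Then $g$ is invariant under translation by $N$, and hence so is $\psi\circ g$. The Fourier coefficients of an $N$-invariant function are supported on the annihilator of $N$, which is $\Gamma\cap\ell$.

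(b) Distinct lines meet only at $0$, so this is Parseval's identity.
\end{proof}

\subsection{A regularization lemma}
The next lemma is the core decomposition from graph theory, applied to additive quadruples. Regularizations with a similar purpose appear in \cite{RS,Xue}.

\begin{lemma}\label{lem:regular}
A finite nonempty subset $A$ of an abelian group can be partitioned into at most $2\log|A|+1$ regular sets.
\end{lemma}

\begin{proof}
For a finite nonempty set $S$, let $k(S)$ be the largest integer $k$ for which some nonempty $T\subseteq S$ has $q_T\ge2^k$ everywhere on $T$. Since $1\le q_T\le|T|^2$, we have $0\le k(S)\le2\log|S|$. Put $k=k(S)$, and let $R$ be the union of all such $T$. Since $q_T(a)$ increases with $T$, we have $q_R\ge2^k$ on $R$.

By the maximality of $k$, every nonempty $T\subseteq R$ has an element $a$ with $q_T(a)<2^{k+1}$. Deleting $a$ lowers $E_+(T)$ by at most $4q_T(a)$, because $a$ occupies each of the four positions in exactly $q_T(a)$ quadruples. Deleting the elements of $R$ one at a time in this way gives $E_+(R)\le2^{k+3}|R|$. Thus $R$ is regular.

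If $S\setminus R$ is nonempty, then $k(S\setminus R)<k(S)$ by the definition of $R$. Starting from $S=A$, we therefore exhaust $A$ after at most $k(A)+1$ steps.
\end{proof}

We combine this with the dyadic layering of the mass function used in \cite[Section 2]{Li}. The support is allowed to be infinite.

\begin{lemma}\label{lem:pieces}
Let $X$ be a discrete random variable of finite entropy with values in a field. There is a partition of $\supp X$ into finite sets $A_i$ such that, with $I$ defined by $X\in A_I$:
\begin{enumerate}
\item[(a)] each $A_i$ is either $\{0\}$ or a regular set not containing $0$;
\item[(b)] $\P(X=x\mid I=i)\le2/|A_i|$ for all $i$ and $x$;
\item[(c)] $H(I)\le2\log(H(X)+2)+\log(2e)$;
\item[(d)] $H(X)-H(I)\le\E\log|A_I|\le H(X)+1$.
\end{enumerate}
\end{lemma}

\begin{proof}
For $j\ge0$ let $D_j=\{x:2^{-j-1}<\P(X=x)\le2^{-j}\}$, and define $J$ by $X\in D_J$. Then $|D_j|<2^{j+1}$ and $\E J\le H(X)$. Make $\{0\}$ a part if $0\in\supp X$, and partition each nonempty $D_j\setminus\{0\}$ by Lemma~\ref{lem:regular}. This gives (a). Masses within a part differ by a factor less than $2$, which gives (b).

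The layer $D_j$ is cut into at most $2j+3$ parts, counting $\{0\}$. By (E1)--(E3) and Jensen's inequality,
\[
 H(I)=H(J)+H(I\mid J)\le\log(1+H(X))+\log e+\log(2H(X)+3),
\]
which implies (c). Finally,
\[
 H(X)-H(I)=H(X\mid I)\le\E\log|A_I|\le\E J+1\le H(X)+1.\qedhere
\]
\end{proof}

\section{A fourth-moment bound for concurrent lines}\label{sec:moment}

We keep the notation of Subsection~\ref{ss:fourier}. This section proves the following estimate.

\begin{theorem}\label{thm:moment}
Let $L,t\ge1$ and $p\ge\max\{2,\log(Lt^2)\}$ be real numbers. Let $P\subset\Gamma$ be a finite set of points with nonzero first coordinates. Suppose that $P$ meets at most $L$ lines, each in at most $t$ points. Then $f_P=f'+f''$, where
\[
 \|f'\|_\infty\le K_1t\qquad\text{and}\qquad\|f''\|_4^4\le K_2L^3t^2.
\]
If $F=\R$, one may take $K_1=32p$ and $K_2=2^{26}p^3$. If $F=\C$, one may take $K_1,K_2\le p^{O(1)}$.
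\end{theorem}

\subsection{Separated sets}
We first isolate the geometric property that the argument uses.

\begin{definition}\label{def:sep}
Let $p\ge2$ and $\kappa\ge1$. A finite set $P\subset\Gamma\setminus\{0\}$ is \emph{$(p,\kappa)$-separated} if there are an ordering $\ell_1,\dots,\ell_k$ of the lines meeting $P$ and functions $\sigma_1,\dots,\sigma_k:\Gamma\to\{-1,0,1\}$ such that:
\begin{enumerate}
\item[(S1)] the $\sigma_i$ have pairwise disjoint supports;
\item[(S2)] $\sigma_i$ is nonzero at every point of $P\cap\ell_i$, and vanishes on $\Gamma\cap\ell_{i'}$ for all $i'\ne i$;
\item[(S3)] $\bigl\|\sum_{i\in C}\sigma_i\bigr\|_{M_p}\le\kappa$ for every interval $C\subseteq\{1,\dots,k\}$.
\end{enumerate}
\end{definition}

\begin{proposition}\label{prop:split}
Under the hypotheses of Theorem~\ref{thm:moment}, suppose also that $P$ is $(p,\kappa)$-separated. Then the conclusion holds with $K_1=32\kappa$ and $K_2=2^{26}p\kappa^2$.
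\end{proposition}

\begin{proof}
Define
\[
 g_i=\frac1t\sum_{z\in P\cap\ell_i}\sigma_i(z)\chi_z.
\]
Then $g_i$ lives on $\ell_i$, and
\begin{equation}\label{eq:gi}
 |g_i|\le1,\qquad\|g_i\|_2^2\le\frac1t,\qquad\frac{f_P}t=\sum_iT_{\sigma_i}g_i.
\end{equation}
For an interval $C$, write $T_C=\sum_{i\in C}T_{\sigma_i}$. By (S2),
\begin{equation}\label{eq:TC}
 T_Cg=T_{\sigma_i}g\qquad\text{whenever $i\in C$ and $g$ lives on $\ell_i$.}
\end{equation}

\emph{Step 1: the decomposition.} Fix a real number $\lambda\in[1,L]$. Put $h_j=4^j\lambda/L$, and let $m\ge0$ be the least integer with $h_m\ge1$. Then $h_m<4$, so $\sum_{j=0}^mh_j<6$. Define
\[
 S_{i,0}=\{|g_i|\le h_0\},\qquad S_{i,j}=\{h_{j-1}<|g_i|\le h_j\}\quad(1\le j\le m).
\]
For each $i$ these sets partition $\T^d$. By Lemma~\ref{lem:lines}(a), both $\one_{S_{i,j}}$ and $g_i\one_{S_{i,j}}$ live on $\ell_i$. Chebyshev's inequality gives
\begin{equation}\label{eq:cheb}
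 \mu(S_{i,j})\le\frac{16}{th_j^2}\qquad(1\le j\le m).
\end{equation}

For $0\le j\le m$, let $\mathcal C_j$ be a partition of $\{1,\dots,k\}$ into at most $8^{-j}L+1$ intervals, each with at most $8^j$ elements. For $C\in\mathcal C_j$, set
\[
 G_{C,j}=\sum_{i\in C}g_i\one_{S_{i,j}},\qquad\nu_{C,j}=\sum_{i\in C}\one_{S_{i,j}},
\]
and split $G_{C,j}$ into
\[
 u_{C,j}=G_{C,j}\one_{\{\nu_{C,j}\le1\}}\qquad\text{and}\qquad v_{C,j}=G_{C,j}\one_{\{\nu_{C,j}\ge2\}}.
\]
By \eqref{eq:gi} and \eqref{eq:TC}, we have $f_P/t=\sum_j\sum_{C\in\mathcal C_j}T_CG_{C,j}$. The intervals in $\mathcal C_0$ are singletons, so $v_{C,0}=0$. Hence $f_P/t=U+V$, where
\[
 U=\sum_{j=0}^m\sum_{C\in\mathcal C_j}T_Cu_{C,j},\qquad V=\sum_{j=1}^m\sum_{C\in\mathcal C_j}T_Cv_{C,j}.
\]

\emph{Step 2: the bound on $U$.} We have $|u_{C,j}|\le h_j$ everywhere. By (S3) and $\lambda\ge1$,
\begin{equation}\label{eq:U}
 \|U\|_p\le\kappa\sum_{j=0}^m(8^{-j}L+1)h_j\le\kappa(2\lambda+6)\le8\kappa\lambda.
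\end{equation}

\emph{Step 3: the bound on $V$.} Let $j\ge1$. Since $\nu^2\le2\nu(\nu-1)$ for $\nu\ge2$,
\[
 |v_{C,j}|^2\le2h_j^2\,\nu_{C,j}(\nu_{C,j}-1)=2h_j^2\sum_{\substack{i,i'\in C\\i\ne i'}}\one_{S_{i,j}}\one_{S_{i',j}}.
\]
Lemma~\ref{lem:lines}(b) and \eqref{eq:cheb} give $\|v_{C,j}\|_2^2\le2^9|C|^2/(t^2h_j^2)$. By (S1), the operators $T_C$ with $C\in\mathcal C_j$ are contractions on $L^2$ with mutually orthogonal ranges. Since $\sum_{C\in\mathcal C_j}|C|^2\le8^jL$, we obtain
\[
 \Bigl\|\sum_{C\in\mathcal C_j}T_Cv_{C,j}\Bigr\|_2^2\le\sum_{C\in\mathcal C_j}\|v_{C,j}\|_2^2\le\frac{2^9\,8^jL}{t^2h_j^2}=\frac{2^{9-j}L^3}{t^2\lambda^2}.
\]
As $\sum_{j\ge1}2^{(9-j)/2}=32+16\sqrt2<55$, it follows that
\begin{equation}\label{eq:V}
 \|V\|_2\le\frac{55L^{3/2}}{t\lambda}.
\end{equation}

\emph{Step 4: integration.} By \eqref{eq:U}, \eqref{eq:V}, and Markov's inequality,
\[
 \mu(|f_P|>32\kappa\lambda t)\le\mu(|U|>16\kappa\lambda)+\mu(|V|>16\kappa\lambda)\le2^{-p}+\frac{12L^3}{\kappa^2t^2\lambda^4}.
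\]
Put $r_0=32\kappa t$. For $r_0\le r\le Lt$ we may take $\lambda=r/r_0$, and we have $2^{-p}\le1/(Lt^2)\le L^3t^2/r^4$. Therefore
\begin{equation}\label{eq:tail}
 \mu(|f_P|>r)\le\frac{(1+12\cdot2^{20}\kappa^2)L^3t^2}{r^4}\le\frac{2^{24}\kappa^2L^3t^2}{r^4}\qquad(r_0\le r\le Lt).
\end{equation}
Let $f'=f_P\one_{\{|f_P|\le r_0\}}$ and $f''=f_P-f'$. Since $|f_P|\le Lt$, the function $f''$ vanishes if $r_0\ge Lt$. Otherwise \eqref{eq:tail} gives
\[
 \|f''\|_4^4=r_0^4\,\mu(|f_P|>r_0)+\int_{r_0}^{Lt}4r^3\mu(|f_P|>r)\,dr\le2^{24}\kappa^2L^3t^2(1+4\ln L).
\]
Finally, $1+4\ln L\le1+4p\ln2\le4p$.
\end{proof}

\subsection{Real lines}
Over $\R$, separation comes from ordering the slopes.

\begin{proof}[Proof of Theorem~\ref{thm:moment} for $F=\R$]
Let $s_1<\dots<s_k$ be the slopes of the lines meeting $P$. Since $\Gamma$ is countable, we can choose
\[
 w_0<s_1<w_1<\dots<s_k<w_k
\]
so that no nonzero point of $\Gamma$ lies on any of the lines $y=w_ix$. Put
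\[
 \sigma_i(x,y)=\tfrac12\bigl(\sgn(y-w_{i-1}x)-\sgn(y-w_ix)\bigr).
\]
On $\Gamma$, this equals $\sgn x$ if $x\ne0$ and $w_{i-1}<y/x<w_i$, and it equals $0$ otherwise. So (S1) and (S2) hold. A sum of consecutive $\sigma_i$ telescopes to half the difference of two sign functions, so Lemma~\ref{lem:sign} gives (S3) with $\kappa=p$. Apply Proposition~\ref{prop:split}.
\end{proof}

\subsection{Complex lines}\label{ss:complex}
Complex slopes have no useful order, and we separate them by repeated bisection. We first restrict one coordinate to a narrow sector, a device also used by Konyagin and Rudnev \cite{KR} in their complex version of Theorem~\ref{thm:sol}. The bisections produce polyhedral cones in $\C^2=\R^4$, whose multiplier norms we now bound.

\begin{lemma}\label{lem:poly}
Let $p\ge2$ and $k\ge1$. If $\Omega\subseteq\R^4$ is defined by at most $k$ homogeneous linear inequalities, each strict or weak, then $\|\one_\Omega\|_{M_p}\le(kp^2)^8$.
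\end{lemma}

\begin{proof}
We have $\one_{\{\phi>0\}}=\frac12(\sgn\phi+(\sgn\phi)^2)$ and $\one_{\{\phi\ge0\}}=1-\one_{\{-\phi>0\}}$. By Lemma~\ref{lem:sign}, the indicator of a single inequality therefore has norm at most $1+\frac12(p+p^2)\le p^2$.

We show by induction that the norm is at most $(kp^2)^{2r}$ when the inequalities involve only the coordinates $z_1,\dots,z_r$. For $r=0$, the set $\Omega$ is empty or all of $\R^4$.

For $r\ge1$, each inequality involving $z_r$ bounds it below or above by a linear form in $z'=(z_1,\dots,z_{r-1})$. List the lower bounds with the strict ones first. For given $z'$, call the first lower bound attaining the largest value \emph{decisive}; it implies all the other lower bounds. The condition that a specified lower bound is decisive consists of one inequality in $z'$ for each other lower bound. Treat the upper bounds in the same way, using the smallest value.

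Partition $\Omega$ according to the decisive lower and upper bounds, ignoring a kind that does not occur. There are at most $k^2$ parts. Each is defined by at most two inequalities involving $z_r$ and at most $k$ inequalities in $z'$. Hence
\[
 \|\one_\Omega\|_{M_p}\le k^2p^4(kp^2)^{2(r-1)}=(kp^2)^{2r}.\qedhere
\]
\end{proof}

For $\beta\in\R$ and $0<\varepsilon<1$, let $\Sigma=\{re^{i\theta}:r>0,\ |\theta-\beta|<\varepsilon\}$. For $s\in\C$, let $R_s=\{(x,sx):x\in\Sigma\}$.

\begin{lemma}\label{lem:cut}
Let $S\subset\C$ be finite with $|S|\ge2$. There are an $\R$-linear map $\phi:\C^2\to\R$ and disjoint sets $S_{-1},S_0,S_1\subseteq S$ with the following properties. Each $S_\tau$ has at most $\frac23|S|$ elements, at most $\varepsilon|S|$ elements of $S$ lie in none of them, and $\sgn\phi=\tau$ throughout $R_s$ whenever $s\in S_\tau$.
\end{lemma}

\begin{proof}
By the centerpoint theorem \cite[Section 1.4]{Mat}, there is $s_0\in\C$ such that every closed half-plane containing $s_0$ contains at least $|S|/3$ points of $S$. Put $S_0=S\cap\{s_0\}$, so that $|S_0|\le1\le\frac23|S|$.

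Given $\theta$, discard each $s\ne s_0$ for which the argument of $e^{i\theta}(s-s_0)$ is within $\varepsilon$ of $\pm\pi/2$. For uniformly random $\theta$, each such $s$ is discarded with probability $2\varepsilon/\pi$. So we may fix $\theta$ for which at most $\varepsilon|S|$ points are discarded. Put each remaining $s\ne s_0$ into $S_1$ or $S_{-1}$ according to the sign of $\re(e^{i\theta}(s-s_0))$. By the choice of $s_0$, both sets have size at most $\frac23|S|$.

Take $\phi(x,y)=\re\bigl(e^{i(\theta-\beta)}(y-s_0x)\bigr)$. On $R_s$ this equals $\re\bigl(e^{i\theta}(s-s_0)\cdot e^{-i\beta}x\bigr)$, and the argument of $e^{-i\beta}x$ lies in $(-\varepsilon,\varepsilon)$. So the signs are as claimed.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:moment} for $F=\C$]
We partition $P$ into $O(p^2)$ sets, each $(p,O(p^{25}))$-separated. The theorem then follows by applying Proposition~\ref{prop:split} to each set and adding the decompositions. Constant factors are absorbed into $p^{O(1)}$ because $p\ge2$.

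Take $\varepsilon=1/(4p)$. Then $O(p)$ sectors $\Sigma$ cover $\C\setminus\{0\}$. So it suffices to assume that $P\subset\Sigma\times\C$ is nonempty, and to partition it into $O(p)$ separated sets. Let $S$ be the set of slopes of the lines meeting $P$.

Build an ordered ternary tree whose nodes are pairs consisting of a cell in $\C^2$ and a set of slopes. The root is $(\C^2,S)$. A node $(\Omega,S')$ is a leaf if $|S'|\le1$. Otherwise, apply Lemma~\ref{lem:cut} to $S'$ and give the node the three children
\[
 (\Omega\cap\{\sgn\phi=\tau\},\,S'_\tau),\qquad\tau=-1,0,1.
\]
The cells of the leaves partition $\C^2$, and at every node $(\Omega,S')$ we have $R_s\subseteq\Omega$ for all $s\in S'$. The depth of the tree is at most $\log_{3/2}L\le2p$. At most $\varepsilon|S|$ slopes are lost in passing from one depth to the next, so at least half of the slopes reach a leaf.

Let $s_1,\dots,s_k$ be the surviving slopes, in the order of their leaves. Let $\ell_i$ be the line of slope $s_i$, and let $P'=P\cap\bigcup_i\ell_i$. Divide the sequence of all leaves into $k$ consecutive runs, the $i$th containing the leaf of $s_i$. Let $\Omega_i$ be the union of the cells in the $i$th run, and let $\sigma_i$ be the indicator of $\Omega_i\cap(\Sigma\times\C)$.

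We check Definition~\ref{def:sep} for $P'$. The $\Omega_i$ are disjoint, which gives (S1). Since $\ell_i\cap(\Sigma\times\C)=R_{s_i}\subseteq\Omega_i$, we also have (S2). For (S3), consider any set of consecutive leaves. The union of their cells is the disjoint union of the cells of the maximal nodes all of whose leaves belong to the set. Such a node is either the root or a child of an ancestor of one of the two end leaves, so there are $O(p)$ of them. Each of these cells, intersected with $\Sigma\times\C$, is defined by $O(p)$ homogeneous linear inequalities, where an equation counts as two. Lemma~\ref{lem:poly} now gives (S3) with $\kappa=O(p\cdot p^{24})$.

The set $P\setminus P'$ meets at most half as many lines as $P$. Repeating the construction exhausts $P$ in at most $\log L+1\le p+1$ rounds.
\end{proof}

\section{An energy Solymosi inequality}\label{sec:energy}

We now test the exponential sum over $P$ against the additive quadruples of $A\times B$. The initial dyadic grouping of lines is Solymosi's \cite{Sol}.

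\begin{proof}[Proof of Theorem~\ref{thm:energy}]
A finitely generated field of characteristic $0$ embeds in $\C$. So we may assume that $A,B\subset F\setminus\{0\}$, with $F=\R$ or $F=\C$. Let $W=A\times B$, let $\Gamma$ be the additive group generated by $W$, and put
\[
 E=E_+(W)=E_+(A)E_+(B),\qquad p=2\log(2n).
\]
Regularity gives
\begin{equation}\label{eq:qW}
 q_W((a,b))=q_A(a)q_B(b)\ge\frac E{64n}\qquad\text{for all }(a,b)\in W.
\end{equation}
The equation $ab=a'b'$ says that $(a,b')$ and $(a',b)$ lie on the same line. Hence
\begin{equation}\label{eq:Ex}
 E_\times(A,B)=\sum_\ell|W\cap\ell|^2.
\end{equation}

Every line contains at most $M=\min\{|A|,|B|\}$ points of $W$. For each $t=2^{-i}M$ with $0\le i\le\lfloor\log M\rfloor$, consider the class of lines with $t/2<|W\cap\ell|\le t$. These classes cover all lines meeting $W$, and there are at most $\log(2n)$ of them.

Fix a nonempty class. Let $L$ be its size, and let $P$ be the set of points of $W$ on its lines. The class contributes at most $Lt^2$ to \eqref{eq:Ex}. We have $Lt/2\le|P|\le n$ and $1\le t^2\le n$, so $Lt^2\le2n^{3/2}\le2^p$. Thus Theorem~\ref{thm:moment} applies and gives $f_P=f'+f''$. By \eqref{eq:qW} and H\"older's inequality,
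\begin{align*}
 \frac{LtE}{128n}\le\sum_{z\in P}q_W(z)=\int f_Pf_W\overline{f_W}^{\,2}
 &\le\|f'\|_\infty\|f_W\|_2\|f_W\|_4^2+\|f''\|_4\|f_W\|_4^3\\
 &\le K_1t\,(nE)^{1/2}+(K_2L^3t^2)^{1/4}E^{3/4}.
\end{align*}
One of the last two terms is at least $LtE/(256n)$. If it is the first, then $L^2E\le2^{16}K_1^2n^3$. Since $L\ge1$ and $t^2\le n$, this gives
\[
 Lt^2E\le2^{16}K_1^2n^4.
\]
If it is the second, then taking fourth powers gives
\[
 Lt^2E\le2^{32}K_2n^4.
\]
For $F=\R$, both bounds are at most $2^{58}p^3n^4=2^{61}n^4\log^3(2n)$. For $F=\C$, both are at most $p^{O(1)}n^4$. Summing over the classes completes the proof.
\end{proof}

The following form also allows the part $\{0\}$, so atoms at zero will need no separate treatment.

\begin{corollary}\label{cor:cross}
Suppose that each of $A,B\subset\R$ is either $\{0\}$ or a regular set not containing $0$, and let $n=|A||B|$. Then
\[
 E_+(A,B)^2\,E_\times(A,B)\le2^{61}n^4\log^4(2n).
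\]
Over any field of characteristic $0$, the left side is at most $n^4(2\log(2n))^{O(1)}$.
\end{corollary}

\begin{proof}
If $A$ or $B$ is $\{0\}$, then $E_+(A,B)=n$ and $E_\times(A,B)=n^2$, so the left side equals $n^4$. Otherwise, let $r_A(x)$ count the representations of $x$ as a difference of two elements of $A$, and define $r_B$ likewise. By Cauchy--Schwarz,
\[
 E_+(A,B)^2=\Bigl(\sum_xr_A(x)r_B(x)\Bigr)^2\le E_+(A)E_+(B),
\]
and Theorem~\ref{thm:energy} applies.
\end{proof}

\section{Proof of the main theorem}\label{sec:main}

\subsection{From energy to entropy}

\begin{proof}[Proof of Theorem~\ref{thm:ent}]
Apply Lemma~\ref{lem:pieces} to $X$ and to $Y$, obtaining partitions $\{A_i\}$ and $\{B_k\}$ with labels $I$ and $K$. Fix $i$ and $k$, and let $n=|A_i||B_k|$. Conditionally on $I=i$ and $K=k$, the variables $X$ and $Y$ remain independent, so each value of $(X,Y)$ has probability at most $4/n$. By (E2),
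\begin{align*}
 H(X+Y\mid I=i,K=k)&\ge2\log n-\log E_+(A_i,B_k)-4,\\
 H(XY\mid I=i,K=k)&\ge2\log n-\log E_\times(A_i,B_k)-4.
\end{align*}
In the real case, Corollary~\ref{cor:cross} therefore gives
\begin{equation}\label{eq:cell}
 2H(X+Y\mid I=i,K=k)+H(XY\mid I=i,K=k)\ge2\log n-4\log\log(2n)-73.
\end{equation}

Let $N=|A_I||B_K|$. By Lemma~\ref{lem:pieces}(c) and the concavity of the logarithm,
\[
 H(I)+H(K)\le4\log\frac{h+4}2+2\log(2e)\le4\log(h+4)+1.
\]
Lemma~\ref{lem:pieces}(d) and Jensen's inequality then give
\[
 \E\log N\ge h-4\log(h+4)-1\qquad\text{and}\qquad\E\log\log(2N)\le\log(h+3).
\]
Averaging \eqref{eq:cell} and using (E1), we conclude that
\[
 2H(X+Y)+H(XY)\ge2\,\E\log N-4\,\E\log\log(2N)-73\ge2h-12\log(h+4)-75.
\]
Over a general field of characteristic $0$, inequality \eqref{eq:cell} holds with other absolute constants in place of $4$ and $73$. The same averaging gives an error of $O(\log(h+4))$.
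\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
Taking $Y=X'$ in \eqref{eq:ent} gives
\[
 3\max\{H(X+X'),H(XX')\}\ge2H(X+X')+H(XX')\ge4H(X)-12\log(H(X)+2)-87.
\]
This proves \eqref{eq:main}, and also Conjecture~\ref{conj:li}. The statement in characteristic $0$ follows in the same way.

For \eqref{eq:sharp}, we perturb the example of \cite{LGK}. The multiplication table estimate of Erd\H os (see \cite{Ford} for the exact order) provides $\gamma>0$ such that
\[
 |\{ij:1\le i,j\le n\}|\le\frac{n^2}{(\log n)^\gamma}
\]
for all large $n$. For such $n$, put
\[
 a=\log n,\qquad\eta=\frac{\gamma\log a}{6a},\qquad\rho=\frac23+\eta<1.
\]
Let $X$ be uniform on $\{1,\dots,n\}$ with probability $\rho$, and $0$ otherwise. Then $H(X)=\rho a+O(1)$. The sum $X+X'$ is nonzero with probability $\rho(2-\rho)$, and it then takes at most $2n$ values. The product $XX'$ is nonzero with probability $\rho^2$. By (E1) and (E2),
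\begin{align*}
 H(X+X')&\le\rho(2-\rho)a+O(1)=\tfrac43\rho a-\tfrac16\rho\gamma\log a+O(1),\\
 H(XX')&\le\rho^2(2a-\gamma\log a)+O(1)=\tfrac43\rho a-\bigl(\rho-\tfrac13\bigr)\rho\gamma\log a+O(1).
\end{align*}
Since $\rho\ge\frac23$, both entropies are at most $\frac43H(X)-\frac\gamma9\log H(X)+O(1)$. So \eqref{eq:sharp} holds with $c=\gamma/10$ for all large $n$.
\end{proof}

\subsection{Consequences for sets}

\begin{proof}[Proof of Corollary~\ref{cor:sets}]
(a) Apply Theorem~\ref{thm:ent} with $X$ uniform on $A$ and $Y$ uniform on $\pm B$. By (E2), $H(X+Y)\le\log|A\pm B|$ and $H(XY)\le\log|AB|$. Hence
\[
 |A\pm B|^2\,|AB|\ge\frac{(|A||B|)^2}{(\log(|A||B|)+4)^{O(1)}}.
\]

(b) Use Lemma~\ref{lem:regular} to partition $A\setminus\{0\}$ into $O(\log(2|A|))$ regular sets. By Theorem~\ref{thm:energy}, each part $R$ has $E_+(R)^2E_\times(R)\le|A|^{8+o(1)}$. So the smaller of its two energies is at most $|A|^{8/3+o(1)}$. Put $R$ into $A_1$ if $E_+(R)\le E_\times(R)$, and into $A_2$ otherwise. If $0\in A$, put it into $A_1$.

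In any abelian group, the fourth root of the energy of a set is the $L^4$ norm of the Fourier transform of its indicator. It is therefore subadditive over disjoint unions. Applying this in the additive group to $A_1$ and in the multiplicative group to $A_2$ costs a factor $O(\log^4(2|A|))$, which proves the claim.
\end{proof}

\section{Open problems}\label{sec:open}

The extremal example for Theorem~\ref{thm:main} depends on its atom at $0$. If $\P(X=0)=0$, is the optimal coefficient larger than $\frac43$? A positive answer would be an entropic version of the theorem of Konyagin and Shkredov \cite{KS}. It cannot come from increasing the coefficient $4$ in Conjecture~\ref{conj:li}, which is already attained by the uniform law on $\{1,\dots,n\}$.

Theorem~\ref{thm:main} places the best constant in front of $\log H(X)$ in the interval $(0,4]$. We have not tried to optimize the upper end, and it would be interesting to know whether the exact value is governed by the multiplication table.

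Finally, our separation of lines uses real half-spaces, which have no counterpart in positive characteristic. Lewko \cite{Lew} has recently extended the Szemer\'edi--Trotter theorem to arbitrary fields. This suggests asking whether Theorem~\ref{thm:ent} holds in a prime field when the supports of $X$ and $Y$ have size at most a small fixed power of the characteristic.

\end{document}
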